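\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\def\E{\mathbb E}\def\P{\mathbb P}\def\R{\mathbb R}\def\I{\mathbb I}
\def\Ac{\mathcal A}\def\Cc{\mathcal C}\def\Fc{\mathcal F}
\def\Gc{\mathcal G}\def\Wc{\mathcal W}
\def\eps{\varepsilon}\def\vp{\varphi}\def\1{\mathbf 1}
\def\step#1#2{\smallskip\noindent\emph{Step #1: #2}}
\begin{document}
\title{On the optimal cost of critically loaded stochastic networks}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper is concerned with the minimal long--run average holding cost of a Markovian processing network at distance $\eps$ from critical load. Harrison's Brownian approximation predicts that this cost is equivalent to $\beta/\eps$, where $\beta$ is the value of a singular control problem with state constraints. We prove this, with a polynomial rate, for any number of bottlenecks and without any hypothesis on the solution of the Brownian problem. When the controller observes each event before acting, as in switched networks, the cost is $\beta/\eps+O(\log(1/\eps))$, and this error cannot be improved. The proof relies on gradient--constrained inequalities, on a face--lift which removes the state constraint, and on an intertwining of random walks with Brownian motion. As an application, we show that the optimal heavy--traffic constant of the $n\times n$ input--queued switch under uniform traffic is asymptotically half that of MaxWeight.

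\vspace{0.5em}
{\bf Keywords:} singular control, gradient constraints, face--lift, heavy traffic, processing networks, input--queued switch.
\end{abstract}

\section{Introduction}
The approximation of heavily loaded networks by singular control problems goes back to Harrison \cite{H88,H96,H00}, and underlies much of the theory of dynamic scheduling, see the survey by Williams \cite{W}. It rests on a conjecture: the value of the Brownian problem should be the limit of the rescaled optimal costs, and an actual policy should attain this limit. The conjecture is well understood under complete resource pooling, that is with a single bottleneck, see Bell and Williams \cite{BW}, Stolyar \cite{S} or Ata and Kumar \cite{AK}. With several bottlenecks, the closest result is due to Budhiraja and Ghosh \cite{BG}. They prove convergence of discounted costs, with no rate, for a class of networks in which each activity uses one server and one buffer. Budhiraja and Johnson \cite{BJ} treat resource sharing networks, including average costs, against a benchmark which is optimal when the workload cost is monotone. Logarithmic error bounds were obtained by Meyn \cite{M03,M05,M09}, for one bottleneck or for workload relaxations with a pathwise optimal solution. To the best of our knowledge, neither the convergence of average costs nor an error bound was known in general.

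The usual way to an error bound is a Taylor expansion of the Brownian value function, see Braverman, Gurvich and Huang \cite{BGH}. Here this function solves a free boundary problem in a polyhedral cone. Its regularity and the form of the optimal control are known only in particular settings \cite{BR,CQ,DF,Hy}. Our argument needs neither.

More precisely, we consider controlled random walks $Q_{k+1}=Q_k+F(a_k,\omega_{k+1})$ in $\mathbb N^m$, and their minimal average holding cost $J^\eps$. We compare $J^\eps$ with the value $\beta$ of the Brownian problem. If the action may depend on the current event, we prove that
$$|J^\eps-\beta/\eps|\le C\log(1/\eps),$$
and a tandem queue shows that the logarithm is needed. If it may not, as in multiclass networks with class--dependent service rates, we prove that $|\eps J^\eps-\beta|\le C\eps^{1/6}$.

Our starting point is the approach of Elie, Moreau and Possama\"i \cite{EMP} to non--Markovian singular control. They characterise the value through an inequality and a cone constraint on the gradient, reach it with controls of bounded rate, and obtain its regularity from its invariance under the face--lift of \cite{BCS}. They do not treat networks or state constraints. In our setting, the face--lift extends the value function outside the state space as a convex function, which turns the state constraint into a locally bounded penalty. The inequality and the gradient constraint then hold on the whole space, and survive convolution with any positive kernel.

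Convolving sub--solutions to get error bounds is an idea of Krylov \cite{K}. The new point is the choice of two different kernels, with Cauchy--type tails, which intertwine the discrete and continuous generators. The logarithm arises as in the heat kernel smoothing used in Stein's method \cite{G}. The policy itself uses discrete review and safety stocks, in the spirit of \cite{H96,AK,M03}. Noise which depends on the action is handled by a convex order argument, as are degenerate diffusions in \cite{EMP}.

As a by--product, we close a gap left by Maguluri and Srikant \cite{MS} for the $n\times n$ input--queued switch under uniform traffic. They computed the heavy--traffic constant of MaxWeight, which is about $n$, while their lower bound for all policies is about $n/2$. We show that the lower bound is the correct one as $n\to\infty$.

Section \ref{S2} introduces the network and its Brownian counterpart. Section \ref{S3} presents the constrained equations and the main theorem, which is proved in Section \ref{S4}. Section \ref{S5} treats unobserved events, and Section \ref{S6} contains the applications. Technical proofs are in the appendices.

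{\bf Notations:} $\1$ is the vector of ones, $\I$ denotes an indicator, and inequalities between vectors are entrywise. The constants $c,C>0$ depend only on the network and may change from line to line. The parameters $\eps,\delta,\rho$ are always assumed small enough.

\section{The network control problem}\label{S2}
\subsection{Preliminaries}
We fix a number $m$ of buffers, finite sets $\Ac$ of actions and $\Omega$ of events, a map $F:\Ac\times\Omega\to\mathbb Z^m$, and $h\in(0,\infty)^m$. The events $\omega_1,\omega_2,\dots$ are i.i.d.\ with law $p^\eps$. An action $a$ is allowed at $q\in\mathbb N^m$ if $q+F(a,\omega)\ge0$ for all $\omega$. A policy chooses an allowed action $a_k$ at each time $k$, using the past and possibly an independent randomisation. We set
$$Q_0=0,\qquad Q_{k+1}=Q_k+F(a_k,\omega_{k+1}),\qquad
J^\eps:=\inf_{\rm policies}\ \limsup_{T\to\infty}\frac1T\sum_{k<T}\E[h\cdot Q_k].$$
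We say that \emph{events are observed} if $\Ac=\prod_\omega\mathcal S(\omega)$ for finite sets $\mathcal S(\omega)\subset\mathbb Z^m$, and $F(a,\omega)=a(\omega)$. In other words, the controller sees $\omega$ and then picks an increment in $\mathcal S(\omega)$.

\begin{assumption}\label{A1}
$(i)$ $p^\eps=p+\eps p'+O(\eps^2)$, with $p(\omega)>0$ for all $\omega$.

$(ii)$ Some action is allowed at $0$, and some state with positive entries can be reached from $0$ with positive probability.

$(iii)$ Let $\mu_a:=\sum_\omega p(\omega)F(a,\omega)$, and let $\Cc$ be the convex cone generated by the $\mu_a$. Then $\R^m_+\subset\Cc\ne\R^m$, and $\sum_ax_a\mu_a=0$ for some probability $x$ on $\Ac$. Such an $x$ is called nominal.
\end{assumption}

Let $M$ be a linear map from $\R^m$ onto $\R^d$ with kernel $\Cc\cap(-\Cc)$. The vector $Mq$ is the workload. We put
$$\Gc:=M\Cc,\qquad\Wc:=M\R^m_+\subset\Gc,\qquad e:=M\1.$$
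Then $\Cc=M^{-1}\Gc$, the polyhedral cone $\Gc$ contains no line, and $e$ is interior to $\Wc$. We can thus fix $\zeta\in\R^d$ and $K_0>0$ with
\begin{equation}\label{geo}
\zeta\cdot u\ge|u|\quad(u\in\Gc),\qquad y+K_0|y|e\in\Wc\quad(y\in\R^d).
\end{equation}
An action is \emph{basic} if $M\mu_a=0$, or equivalently if some nominal $x$ charges it. We also define
$$\theta_a:=-\sum_\omega p'(\omega)MF(a,\omega),\qquad\Sigma_a:=\sum_\omega p(\omega)MF(a,\omega)\big(MF(a,\omega)\big)^\top.$$

\begin{assumption}\label{A2}
$(i)$ $\theta:=\sum_ax_a\theta_a$ and $\Sigma:=\sum_ax_a\Sigma_a$ are the same for all nominal $x$.

$(ii)$ $\Sigma$ is invertible and $\theta$ is interior to $\Gc$.
\end{assumption}

Both assumptions are in force throughout. Except in Section \ref{S6}, we choose $M$ so that $\Sigma=I$.

\begin{remark}
Assumption \ref{A1}$(iii)$ says that the limiting network is critical, and that on average any buffer can be made to grow while the others stay level. The condition on $\theta$ says that every bottleneck has slack of order $\eps$. Assumption \ref{A2}$(i)$ is automatic when events are observed, see Section \ref{end}. Processing networks with exponential clocks fit the model after uniformisation, with the extreme allocations as actions. For them, Assumption \ref{A2}$(i)$ follows from the uniqueness of the nominal allocation required in \cite{H00}.
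\end{remark}

\subsection{The Brownian control problem}
For $w\in\Wc$, let $g(w):=\min\{h\cdot q:q\ge0,\ Mq=w\}$. The minimum is attained at a point $q^*(w)$ which can be chosen continuous and piecewise linear in $w$ \cite{WW}, hence Lipschitz. The function $g$ is convex and positively homogeneous, with $g(w)\ge c|w|$ on $\Wc$. We extend it to a Lipschitz function on $\R^d$.

Let $X$ be a Brownian motion started at $0$, with drift $-\theta$ and covariance $\Sigma$, on any filtered space. Its generator is denoted by $L$. A control is an adapted c\`adl\`ag process $U$ with $U_{0-}=0$ and increments in $\Gc$, such that $X+U$ stays in $\Wc$. The workload formulation \cite{H00} of the Brownian problem is
$$\beta:=\inf_U\ \limsup_{T\to\infty}\frac1T\,\E\int_0^Tg(X_t+U_t)\,dt.$$

\section{The corresponding constrained equations}\label{S3}
\subsection{Face--lifted value functions}
We call $\vp$ \emph{monotone} if $\vp(w+u)\ge\vp(w)$ for all $u\in\Gc$. This is the gradient constraint: $D\vp$ must lie in the dual cone of $\Gc$. We fix a constant $R_0$, large enough for all the laws used below.

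\begin{definition}
A law $\pi$ on $\R^d$, with a time step $\tau\in(0,\delta^2]$, is $\delta$--consistent if it is supported in $\{|\xi|\le R_0\sqrt\tau\}$ and
$$\Big|\frac1\tau\int\xi\,d\pi+\theta\Big|\le\delta,\qquad\Big|\frac1\tau\int\xi\xi^\top d\pi-I\Big|\le\delta.$$
We then write $L_\pi\vp(w):=\tau^{-1}\int\big(\vp(w+\xi)-\vp(w)\big)\pi(d\xi)$.
\end{definition}

Taylor's formula gives
\begin{equation}\label{taylor}
|(L_\pi-L)\vp(w)|\le C\delta\sum_{j=1}^3\ \sup_{|\xi|\le R_0\sqrt\tau}|D^j\vp(w+\xi)|.
\end{equation}
The next result is proved in Appendix \ref{AppA}.

\begin{proposition}\label{P:V}
Let $\pi$ be $\delta$--consistent. There are $\eta=\eta(\pi)\in[0,C]$ and a convex monotone $V:\R^d\to\R_+$, with $V(0)=0$, such that the following hold.

$(i)$ For every $w\in\R^d$,
\begin{equation}\label{bell}
V(w)=\min_{v\in(w+\Gc)\cap\Wc}\Big\{\tau(g(v)-\eta)+\int V(v+\xi)\pi(d\xi)\Big\}.
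\end{equation}
$(ii)$ $\sqrt{1+V}$ is $C$--Lipschitz on $\R^d$, and $V(w)\ge c|w|^2-C$ on $\Wc$.

$(iii)$ Let $(v_k)$ be adapted and $\Wc$--valued, with $v_{k+1}-v_k-\xi_{k+1}\in\Gc$, where $\xi_{k+1}$ has law $\pi$ and is independent of the past. Then $\limsup_n\frac1n\sum_{k<n}\E[g(v_k)]\ge\eta$.
\end{proposition}

Let $\mathsf v(w)$ be the minimiser of least norm in \eqref{bell}. Monotonicity gives $V(w)\le V(\mathsf v(w))$, and \eqref{bell} at the point $\mathsf v(w)$ gives the converse. Hence
\begin{equation}\label{noact}
V(\mathsf v(w))=V(w),\qquad (L_\pi V+g)(\mathsf v(w))=\eta.
\end{equation}
Equation \eqref{bell} defines $V$ outside $\Wc$ by a face--lift. This has the following consequence.

\begin{lemma}\label{L:pen}
On all of $\R^d$, we have $L_\pi V+g\ge\eta-C(1+|w|)\I_{\{w\notin\Wc\}}$.
\end{lemma}
\begin{proof}
For $w\in\Wc$, take $v=w$ in \eqref{bell}. For any $w$, Jensen's inequality and $|DV|\le C(1+|w|)$ give $L_\pi V(w)\ge\tau^{-1}\big(V(w+\int\xi\,d\pi)-V(w)\big)\ge-C(1+|w|)$.
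\end{proof}

\subsection{Main result and sketch of proof}
\begin{theorem}\label{T:main}
Let Assumptions \ref{A1} and \ref{A2} hold, and let events be observed. Then
$$\Big|J^\eps-\frac\beta\eps\Big|\le C\log\frac1\eps.$$
\end{theorem}

The proof has three parts.
\begin{itemize}
\item[$(i)$] We transfer the inequality of Lemma \ref{L:pen} from one consistent law to another, which compares their constants $\eta$.
\item[$(ii)$] We identify the limit of these constants with $\beta$.
\item[$(iii)$] We show that the network, which acts at a bounded rate, can follow the optimal chain of \eqref{bell} at a logarithmic cost.
\end{itemize}

\section{Proof of Theorem \ref{T:main}}\label{S4}
\subsection{A comparison between noises}
An \emph{averaging operator} is a map $\vp\mapsto\int\vp(\cdot+y)\mathsf a(y)dy$, where the kernel $\mathsf a$ is a probability density. Such operators preserve monotonicity, and commute with each other, with $L$ and with $L_\pi$. We write $\delta':=\delta\log(1/\delta)$.

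\begin{lemma}\label{L:int}
There is an averaging operator $A$, depending on $\delta$, whose kernel satisfies
\begin{equation}\label{tails}
\int|y|\mathsf a(y)dy\le C\delta',\qquad\int_{|y|\ge z}(1+|y|)\mathsf a(y)dy\le\frac{C\delta}{\delta+z}\quad(z\ge0),
\end{equation}
and which has the following property. For each $\delta$--consistent $\pi$, there is an averaging operator $A_\pi$ with kernel at most $2\mathsf a$ such that
$$|L_\pi A\vp-LA_\pi\vp|\le C\delta(1+|w|)\quad\text{whenever }|D\vp|\le1+|w|.$$
\end{lemma}
\begin{proof}
Let $P_t$ be the semigroup of $X$, $\mathsf p_t$ its Gaussian kernel, and $E:=L_\pi-L$. For $s\le2$, $j\le3$ and $|\xi|\le R_0\sqrt s$, we have $|D^j\mathsf p_s(y+\xi)|\le Cs^{-j/2}\mathsf p_{2s}(y)$. By \eqref{taylor}, for $s\in[\tau,2]$ the kernel of $EP_s$ is therefore bounded in absolute value by $C_0\delta s^{-3/2}\mathsf p_{2s}$, for some $C_0\ge1$. Its integral is zero.

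Let $t_0:=(4C_0\delta)^2$, and let $\nu(dt):=Zt^{-3/2}dt$ be normalised to a probability on $[t_0,2]$. Then $2C_0\delta\le Z\le4C_0\delta$. Define
$$A:=\int P_t\,\nu(dt),\qquad A_\pi:=A-\int_{t_0}^1\nu([t_0,s])\,EP_s\,ds.$$
The kernel of $A_\pi-A$ has integral zero and is bounded in absolute value by
$$C_0\delta\int_{t_0}^1s^{-3/2}\mathsf p_{2s}\,ds=\sqrt2\,C_0\delta\int_{2t_0}^2t^{-3/2}\mathsf p_t\,dt\le\mathsf a.$$
So $A_\pi$ is an averaging operator with kernel at most $2\mathsf a$. Since $\int_t^1LP_sds=P_1-P_t$, Fubini's theorem gives
$$L_\pi A-LA_\pi=EA+\int_{t_0}^1E(P_1-P_t)\,\nu(dt)=\int EP_{t\vee1}\,\nu(dt).$$
We apply this to $\vp-\vp(w)$, and use the kernel bound for $s\in[1,2]$. This yields the stated estimate. Finally, \eqref{tails} follows by integrating against $\nu$ the bounds $\int|y|\mathsf p_t\le C\sqrt t$ and $\int_{|y|\ge z}(1+|y|)\mathsf p_t\le C\min(1,t/z^2)$.
\end{proof}

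\begin{proposition}\label{P:comp}
If $\pi$ and $\tilde\pi$ are $\delta$--consistent, possibly with different time steps, then $|\eta(\pi)-\eta(\tilde\pi)|\le C\delta'$.
\end{proposition}
\begin{proof}
Let $(\eta,V)$ and $(\tilde\eta,\tilde V)$ be the corresponding solutions. By symmetry, it suffices to bound $\tilde\eta-\eta$ from above.

\step1{transfer.} The function $\vp_0:=AA_{\tilde\pi}\tilde V$ is monotone and has at most quadratic growth. Using Lemma \ref{L:int} twice,
$$L_\pi\vp_0=LA_\pi A_{\tilde\pi}\tilde V+O\big(\delta(1+|w|)\big)=AA_\pi L_{\tilde\pi}\tilde V+O\big(\delta(1+|w|)\big).$$
The kernel of $AA_\pi$ is at most $2\mathsf a*\mathsf a$, so it also satisfies \eqref{tails}. Let $n_i$ be the unit inner normals to the facets of $\Wc$. If $w\in\Wc$ and $w+y\notin\Wc$, then $|y|\ge\min_in_i\cdot w$. Lemma \ref{L:pen} thus gives, on $\Wc$,
\begin{equation}\label{transfer}
L_\pi\vp_0+g\ge\tilde\eta-C(1+|w|)\Big(\delta'+\sum_i\frac{\delta}{\delta+n_i\cdot w}\Big).
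\end{equation}

\step2{a barrier.} Let $\Wc_1$ be the convex set of points within distance $1$ of $\Wc$. On $\Wc_1$, the function $\bar s(w):=\zeta\cdot w+|\zeta|+1$ is comparable to $1+|w|$. Define $f$ by
$$f(0)=f'(0)=0,\qquad f''(z)=\frac{\delta}{(\delta+|z|)(1+|z|)}.$$
Then $|f'|\le C\delta'$ and $\delta/(\delta+|z|)\le2f''(z)+\delta$. Moreover $f''$ changes by a bounded factor over distances $R_0\delta$. With $f_i(w):=f(n_i\cdot w)$, Taylor's formula gives $L_\pi f_i\ge cf''(n_i\cdot w)-C\delta'$. Hence, on $\Wc$,
$$L_\pi(\bar sf_i)\ge c\bar sf''(n_i\cdot w)-C\delta'\bar s,\qquad L_\pi(\bar s^2)\ge-C\bar s.$$
Set $\vp:=\vp_0+C_1\bar s\sum_if_i+C_2\delta'\bar s^2$. We take $C_1$ large enough to absorb the sum in \eqref{transfer}. For $u\in\Gc$, we have $D(\bar sf_i)\cdot u\ge-C\delta'\bar s|u|$ and $D(\bar s^2)\cdot u\ge2\bar s|u|$ on $\Wc_1$. So $\vp$ is monotone on $\Wc_1$ for $C_2$ large. As $g\ge c|w|$ on $\Wc$, we obtain, with $\kappa:=C\delta'$,
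$$L_\pi\vp+(1+\kappa)g\ge\tilde\eta-\kappa\quad\text{on }\Wc.$$

\step3{maximum principle.} For $\lambda>0$, let $\Psi:=\vp-(1+\kappa)V-\lambda V^2$. By Proposition \ref{P:V}$(ii)$, $\Psi$ has a maximum on $\Wc$. By \eqref{noact}, $\Psi(w)\le\Psi(\mathsf v(w))$ on $\Wc_1$. The maximum over $\Wc_1$ is therefore attained at a point $v$ in the range of $\mathsf v$, and $L_\pi\Psi(v)\le0$. At this point
$$L_\pi V=\eta-g,\qquad L_\pi(V^2)\le2V(\eta-g)+C(1+V)\le C.$$
Hence $\tilde\eta-\kappa\le(1+\kappa)\eta+C\lambda$, and we let $\lambda\to0$.
\end{proof}

Thus $\eta(\pi)$ has a limit $\eta_*$ as $\delta\to0$, and $|\eta(\pi)-\eta_*|\le C\delta'$. The next result is proved in Appendix \ref{AppB}.

\begin{proposition}\label{P:id}
$(i)$ For each $\rho$, there is a bounded smooth monotone $\vp$, with $|D^j\vp|\le C\rho^{-j}$ for $1\le j\le4$, such that $L\vp+(1+C\rho)g\ge\eta_*-C\rho$ on $\Wc$.

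$(ii)$ $\eta_*=\beta$. In particular, $|\eta(\pi)-\beta|\le C\delta\log(1/\delta)$ for every $\delta$--consistent $\pi$.
\end{proposition}

\subsection{Controls of bounded rate}
We now isolate what the network needs in order to follow a singular control. Let $(\Fc_k)$ denote the history.

\begin{definition}
Let $\gamma\in[\sqrt\eps,1]$, and let $\pi$ be $\delta$--consistent with time step $\eps^2$. A $(\gamma,\pi)$--mechanism consists of
\begin{itemize}
\item a fixed finite family $(\mathsf c_j)$ generating the cone $\Cc$;
\item i.i.d.\ labels $I_{k+1}$, independent of $\Fc_k$, with $\P[I_{k+1}=j]\ge c\gamma$ for each $j$;
\item for each $\Fc_k$--measurable set $\Pi_k$ of indices, a randomised action under which
$$Q_{k+1}-Q_k=N_{k+1}+\mathsf c_{I_{k+1}}\I_{\{I_{k+1}\in\Pi_k\}},$$
where $|N_{k+1}|\le C$, $|\E[N_{k+1}|\Fc_k]|\le C\eps$, and $\E[\vp(\eps MN_{k+1})|\Fc_k]\le\int\vp\,d\pi$ for all convex monotone $\vp$.
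\end{itemize}
The mechanism is only used at states where all actions are allowed.
\end{definition}

\begin{proposition}\label{P:track}
If a $(\gamma,\pi)$--mechanism exists, then $J^\eps\le\eta(\pi)/\eps+C\gamma^{-1}\log(1/\eps)$.
\end{proposition}

The policy is constructed in Appendix \ref{AppB}.

\subsection{End of the proof}\label{end}
Let events be observed, let $a$ be basic, $a'\in\Ac$ and $\omega\in\Omega$. Let $a''$ agree with $a'$ at $\omega$ and with $a$ elsewhere. Since $-\mu_a\in\Cc$,
\begin{equation}\label{dom}
p(\omega)\big(a'(\omega)-a(\omega)\big)=\mu_{a''}-\mu_a\in\Cc.
\end{equation}
As $\Gc$ contains no line, $\xi(\omega):=Ma(\omega)$ is the same for all basic $a$. The law $\pi^\eps$ of $\eps\xi(\omega_1)$ is $C\eps$--consistent with time step $\eps^2$.

Under any policy, \eqref{dom} shows that $v_k:=\eps MQ_k$ satisfies the hypothesis of Proposition \ref{P:V}$(iii)$. Since $h\cdot q\ge g(Mq)$, we get $J^\eps\ge\eta(\pi^\eps)/\eps$.

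Conversely, draw at each step $a$ from a nominal $x$, and $a'$ uniformly in $\Ac$. The label is $j=(\omega,a,a')$, where $\omega$ is the current event, and $\mathsf c_j:=a'(\omega)-a(\omega)$. Play the increment $a'(\omega)$ if $j\in\Pi_k$, and $a(\omega)$ otherwise. The $\mathsf c_j$ lie in $\Cc$ by \eqref{dom}. They generate it, because $\mu_{a'}=\sum_{a,\omega}x_ap(\omega)\mathsf c_{(\omega,a,a')}$. With $N:=a(\omega)$, this is a $(1,\pi^\eps)$--mechanism. Propositions \ref{P:track} and \ref{P:id}$(ii)$ complete the proof.\qed

\section{Extension to unobserved events}\label{S5}
When the action precedes the event, the workload noise depends on the policy. The Brownian approximation remains valid, with a larger error bound.

\begin{theorem}\label{T:gen}
Let Assumptions \ref{A1} and \ref{A2} hold. Then $\eps J^\eps\to\beta$, and more precisely
$$-C\eps^{1/6}\le\eps J^\eps-\beta\le C\eps^{1/2}\log(1/\eps).$$
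\end{theorem}
\begin{proof}
The lower bound is proved in Appendix \ref{AppC}. For the upper bound, let $\gamma:=\sqrt\eps$ and $\mathsf c_a:=\mu_a$. Draw a label $I$, equal to each $a\in\Ac$ with probability $\gamma/|\Ac|$, and to $0$ otherwise. Play $I$ if $I\in\Pi_k$, and otherwise an action drawn from a nominal $x$.

Given $I=0$, the variable $\eps MN$ has a fixed $C\eps$--consistent law $\pi^\eps$. Given the past and any other value of $I$, the variable $MN$ is bounded, with a mean $\bar n=O(\eps)$. By \eqref{geo}, $C\eps e-\bar n\in\Gc$. Let $z_0,\dots,z_d$ be the vertices of a large fixed simplex with barycentre $0$. Then $MN-\bar n$ is a convex combination of the $z_i$, whose weights have mean $1/(d+1)$. For $\vp$ convex and monotone, the conditional expectation of $\vp(\eps MN)$ is thus at most $\int\vp\,d\bar\pi$, where $\bar\pi$ is uniform on the points $\eps z_i+C\eps^2e$.

We have built a $(\gamma,\pi)$--mechanism for $\pi:=(1-\gamma)\pi^\eps+\gamma\bar\pi$, which is $C\gamma$--consistent. Propositions \ref{P:track} and \ref{P:id}$(ii)$ give $\eps J^\eps\le\beta+C(\gamma+\eps/\gamma)\log(1/\eps)$.
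\end{proof}

\begin{remark}
We do not claim that the exponents in Theorem \ref{T:gen} are optimal. Our model also excludes general renewal primitives, which are allowed in \cite{BG}. When Assumption \ref{A2}$(i)$ fails, one expects a different limit, in which the covariance is controlled too, see \cite{ACR}.
\end{remark}

\section{Applications: sharpness and the input--queued switch}\label{S6}
\subsection{The logarithm cannot be removed}
The need for logarithmic safety stocks in tandem queues is known, see \cite{M05}. We include a short proof. Take three observed events, with probabilities $\frac14-\eps$, $\frac12+\eps$, $\frac14$, and increment sets
$$\{(1,0)\},\qquad\{(0,0),(-1,1)\},\qquad\{(0,0),(0,-1)\}.$$
Let $h=(1,2)$. Our assumptions hold with $Mq=q_1+q_2$, $\theta=1$, $\Sigma=\frac12$ and $g(w)=w$. Reflection at $0$ is optimal, so $\beta=\frac14$.

\begin{proposition}
For this network, $J^\eps\ge\beta/\eps+c\log(1/\eps)$.
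\end{proposition}
\begin{proof}
Fix a policy of finite cost. All averages are taken along horizons $T\to\infty$ for which $\E|Q_T|/T\to0$. The workload dominates the reflected walk, whose stationary mean is $\frac1{4\eps}-1$. Call a step wasted if the third event occurs and no job leaves. By flow balance, wasted steps have frequency $\eps$. If the second buffer holds at most $j$ jobs, one of the next $j+1$ steps is wasted with probability at least $4^{-j-1}$. Such states thus have frequency at most $(j+1)4^{j+1}\eps$, which is below $\frac12$ for $j=\lfloor c\log(1/\eps)\rfloor$. Since $h\cdot q=Mq+q_2$, the cost is at least $\frac1{4\eps}-1+\frac j2$.
\end{proof}

\subsection{The input--queued switch}
There are $n^2$ buffers arranged in a matrix, with $n\ge2$ and $h=\1$. The event $\omega$ is a matrix of independent Bernoulli arrivals with parameter $(1-\eps)/n$. The increments are $\omega$ minus a partial permutation matrix. Maguluri and Srikant \cite{MS} proved that $\eps$ times the cost of MaxWeight converges to
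$$\beta_n^{\rm MW}:=n-\frac32+\frac1{2n},$$
and gave the lower bound $(n-1)/2$ for all policies.

\begin{theorem}
We have $J^\eps=\beta_n/\eps+O(\log(1/\eps))$ for each $n$, where, for an absolute constant $C$,
$$\frac{n-1}2\le\beta_n\le\frac n2+C\sqrt{n\log n}.$$
Moreover $\beta_n<\beta_n^{\rm MW}$ for every $n\ge3$.
\end{theorem}
\begin{proof}
Here $\Cc$ consists of the matrices with non--negative row and column sums. The workload is the pair $(r,r')$ of these sums, and
$$\Gc=\Wc=\Big\{(r,r')\ge0:\ \sum_ir_i=\sum_jr'_j=:S\Big\},\qquad g=S,\qquad\theta=\1.$$
With $\alpha:=1-1/n$, each coordinate of $X$ has variance rate $\alpha$. The covariance rate is $\alpha/n$ between a row and a column, and $0$ between two distinct rows or two distinct columns. The assumptions hold on the span of $\Wc$, which has dimension $2n-1$. So Theorem \ref{T:main} applies. Each row sum of $X+U$ dominates a reflected Brownian motion with stationary mean $\alpha/2$, which gives the lower bound.

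For the upper bound, fix $t\in[0,1)$, put $\lambda:=2/(\alpha(2-t))$, and consider the convex function
$$\Phi:=\lambda\Big(\sum_ir_i+\sum_jr'_j-tn\min_ir_i-tn\min_jr'_j\Big).$$
Consider Brownian motion in $\Wc$ with covariance $\Sigma$, drift $-\frac12\Sigma D\Phi$, and reflection along $\Sigma$ times the inner normals. This process exists and has an invariant law proportional to $\exp(-\Phi)$, as is classical for convex potentials \cite{Ce,ASZ}. Almost everywhere, each coordinate of $\Sigma D\Phi$ is at most $\alpha\lambda+\alpha\lambda(1-t)=2$. Thus $\theta-\frac12\Sigma D\Phi\in\Gc$. The reflection directions are in $\Gc$ too, since $\Sigma$ has non--negative entries. The stationary process is therefore of the form $X+U$, for a control $U$ with an initial jump.

Lebesgue measure on $\Wc$ is proportional to $S^{2n-2}dS$ times the uniform laws of $r/S$ and $r'/S$ on the simplex. Under these laws, $Y_1:=n\min_ir_i/S$ and $Y_2:=n\min_jr'_j/S$ are independent, with density $(n-1)(1-y)^{n-2}$ on $[0,1]$. With $Y:=(Y_1+Y_2)/2$, we have $\Phi=2\lambda S(1-tY)$. Integrating in $S$ gives
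\begin{equation}\label{sw}
\beta_n\le\frac{(2n-1)\alpha(2-t)}4\,R(t),\qquad R(t):=\frac{\E[(1-tY)^{-2n}]}{\E[(1-tY)^{-2n+1}]}.
\end{equation}
At $t=0$ the right--hand side equals $\beta_n^{\rm MW}$, and its logarithmic derivative is $-\frac12+\E[Y]=-\frac12+\frac1n$. This is negative for $n\ge3$.

Finally, let $n$ be large and $u:=1-t=\sqrt{\log n/n}$. We use $(1-Y_1)(1-Y_2)\le(1-Y)^2$ and $(1-Y)/(1-tY)\le\exp(-uY)$ to get
$$\E\big[(1-tY)^{-2n}\I_{\{Y\ge5u\}}\big]\le n^2u^{-4}\exp\big(-5(2n-4)u^2\big)\le\frac1n.$$
The denominator of $R(t)$ is at least $1$. Hence $R(t)\le(1-5u)^{-1}+1/n$, and \eqref{sw} gives the result.
\end{proof}

\appendix
\section{Technical proofs for Section \ref{S3}}\label{AppA}
\begin{proof}[Proof of Proposition \ref{P:V}]
We use a vanishing discount.

\step1{the discounted problem.} For $z\in(0,1)$, iterate from $0$ the right--hand side of
\begin{equation}\label{disc}
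V_z(w)=\min_{v\in(w+\Gc)\cap\Wc}\Big\{\tau g(v)+z\int V_z(v+\xi)\pi(d\xi)\Big\}.
\end{equation}
The iterates increase, and are convex and monotone. They are bounded by $C_{z,\tau}(1+|w|)$, since one may push by $K_0|w|e$ initially and by $K_0|\xi|e$ after each step $\xi$. Hence they converge locally uniformly. As $g$ is coercive on $\Wc$, the limit solves \eqref{disc}. Since $\Wc\subset\Gc$, we have $V_z\ge V_z(0)$.

\step2{a uniform bound.} Let $\tilde\theta:=-\tau^{-1}\int\xi\,d\pi$. There is a fixed $c_0\in(0,1]$ with $\tilde\theta-c_0e\in\Gc$. Let $S_k$ be the centred random walk associated with $\pi$, and $S_k^*:=\max_{j\le k}|S_j|$. For $r\ge1$ and $n:=\lfloor r/(c_0\tau)\rfloor$, the states
$$v_k:=(r-c_0k\tau)e+S_k+K_0S_k^*e,\qquad k\le n,$$
lie in $\Wc$, and $v_{k+1}-v_k-\xi_{k+1}\in\Gc$. Also $(1+2K_0S_n^*)e-v_n\in\Gc$ and $\E[(S_n^*)^2]\le Cr$. With $f(t):=V_z(te)-V_z(0)$, iteration of \eqref{disc} gives
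\begin{equation}\label{contr}
(1-z^n)V_z(0)+f(r)\le Cr^2+\E\big[f(1+2K_0S_n^*)\big].
\end{equation}
For $R\ge1$, the number $\Lambda:=\sup_{r\ge R}f(r)/r^2$ is finite. Convexity gives $f(t)\le\Lambda(Rt+t^2)$ for all $t\ge0$. Then \eqref{contr} yields $\Lambda\le C+C\Lambda/\sqrt R$, so $\Lambda\le C$ for a large fixed $R$.

By \eqref{geo} and monotonicity, $0\le V_z-V_z(0)\le C(1+|w|^2)$. Taking $r=R$ in \eqref{contr} shows that $\limsup_{z\uparrow1}(1-z)V_z(0)/\tau\le C$. Along a sequence $z\uparrow1$, we thus have $(1-z)V_z(0)/\tau\to\eta$ and $V_z-V_z(0)\to V$ locally uniformly. The minimisers in \eqref{disc} stay bounded, and $(i)$ follows.

\step3{proof of $(ii)$.} Let $w\in\Wc$, $v_0:=\mathsf v(w)$ and $v_{k+1}:=\mathsf v(v_k+\xi_{k+1})$. As $V\ge0$,
$$V(w)\ge\tau\sum_{k<n}\big(\E[g(v_k)]-\eta\big),\qquad\E[g(v_k)]\ge c\,\E[\zeta\cdot v_k]\ge c(|w|-Ck\tau).$$
Taking $n\tau$ to be a small multiple of $|w|$ gives $V(w)\ge c|w|^2-C$. Next, convexity and quadratic growth imply $|DV|\le C(1+|w|)$. For any $w\in\R^d$ and $v=\mathsf v(w)$, monotonicity and \eqref{noact} give
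$$V(w+y)-V(w)\le V(v+y)-V(v)\le C(1+|v|+|y|)|y|.$$
Since $|v|\le C\sqrt{1+V(w)}$, we get $|DV|\le C\sqrt{1+V}$.

\step4{proof of $(iii)$.} We may assume that the average cost is finite, so that $\liminf_n\E|v_n|<\infty$. By \eqref{disc},
$$\E[V_z(v_k)]\le\tau\E[g(v_k)]+\E[V_z(v_{k+1})]-(1-z)V_z(0).$$
We sum over $k$ and use the linear growth of $V_z$. The average cost is thus at least $(1-z)V_z(0)/\tau$, and we let $z\uparrow1$.
\end{proof}

\section{Technical proofs for Section \ref{S4}}\label{AppB}
\begin{proof}[Proof of Proposition \ref{P:id}]
Let $T_0:=0$, and let $T_{k+1}$ be the first time after $T_k$ at which $|X-X_{T_k}|=r$. Put $\tau:=\E[T_1]$. By It\^o's formula,
$$\E[X_{T_1}]=-\theta\tau,\qquad\E[X_{T_1}X_{T_1}^\top]=\tau(I+O(r)).$$
In particular $r^2=\tau(d+O(r))$, and the law $\pi_r$ of $X_{T_1}$ is $Cr$--consistent.

$(i)$ Let $V$ correspond to a $\rho^4$--consistent law $\pi$. Choose a smooth non--decreasing $\chi$ on $\R_+$ with $\chi'\le1$ and $|\chi''|\le C\rho^2$, such that $\chi'=1$ on $[0,\rho^{-2}]$ and $\chi'=0$ on $[2\rho^{-2},\infty)$. By Proposition \ref{P:V}$(ii)$, $\chi(V)$ is bounded, monotone and $C/\rho$--Lipschitz. Moreover, on $\Wc$,
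$$L_\pi\chi(V)\ge\chi'(V)L_\pi V-C\I_{\{g\ge c/\rho\}}\ge\eta-(1+C\rho)g.$$
For the first inequality, the second order remainder vanishes unless $\sqrt{1+V}$ is of order $1/\rho$, and the increments of $V$ are then $O(\sqrt\tau/\rho)$. For the second, $g\ge\eta$ wherever $\chi'(V)<1$.

Let $\mathsf k$ be a smooth probability density with compact support in $\Wc$, and $\vp(w):=\int\chi(V(w+\rho y))\mathsf k(y)dy$. This function has the required derivative bounds. Since $\Wc+\Wc\subset\Wc$, it satisfies $L_\pi\vp+(1+C\rho)g\ge\eta-C\rho$ on $\Wc$. We conclude with \eqref{taylor} and $|\eta-\eta_*|\le C\rho$.

$(ii)$ Apply It\^o's formula to $\vp(X+U)$, for any control $U$. The terms involving $U$ are non--negative by monotonicity, and $\vp$ is bounded. Hence $(1+C\rho)\beta\ge\eta_*-C\rho$, so that $\beta\ge\eta_*$.

Conversely, take $\pi=\pi_r$, $v_0:=\mathsf v(0)$ and $v_{k+1}:=\mathsf v(v_k+X_{T_{k+1}}-X_{T_k})$. The process equal to $v_k+X_t-X_{T_k}+K_0re$ on $[T_k,T_{k+1})$ is of the form $X+U$ for a control $U$. Let $n$ be the first index with $T_n>T$. By \eqref{noact}, optional stopping and $V\ge0$, the expected cost up to time $T$ is at most
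$$\tau\,\E\sum_{k<n}\big(g(v_k)+Cr\big)\le\big(\eta(\pi_r)+Cr\big)\,\tau\E[n].$$
Wald's identity gives $\tau\E[n]=\E[T_n]\le T+Cr^2$. Thus $\beta\le\eta(\pi_r)+Cr$, and we let $r\to0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{P:track}]
We use a block length $\ell$, a tolerance $\Delta$ and a safety stock $\sigma$, given by
$$\Delta:=c_1\gamma\ell,\qquad\sigma:=C_1\Delta,\qquad\ell:=\lceil C_2\gamma^{-2}\log(1/\eps)\rceil.$$
The constants $c_1,C_1,C_2$ are chosen in this order. Note that $\sigma\le C\gamma^{-1}\log(1/\eps)$ and $\ell+\sigma\le\eps^{-2}$.

\step1{recovery.} From any state, the network can reach $\{Q\ge\sigma\1\}$ after a number $n\ge\ell+\sigma$ of steps with $\E[n^2]\le C(\ell+\sigma)^2$. We call this a recovery.

To see it, first play for $\lceil\ell+\sigma\rceil$ steps an action allowed at $0$. Since $\1\in\Cc$, some mixture of actions has positive drift in every buffer. Started above a large fixed level, this mixture remains allowed forever with probability at least $\frac12$. That level can be reached from any state in a bounded number of steps with probability at least $c$, by repeating the path of Assumption \ref{A1}$(ii)$. We try these two stages in turn, and start again upon failure. Each trial succeeds with probability at least $c$, and its duration has second moment $O(\sigma^2)$. This proves the claim.

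\step2{the policy.} After an initial recovery, time is divided into cycles. A cycle is a block of at most $\ell$ steps which uses the mechanism, followed by a recovery if the block fails.

Let $\bar{\mathsf v}(w):=\mathsf v(\eps w)/\eps$. Choose $K_1$ such that $K_1\zeta\cdot e\ge1$ and $K_1e-MF\in\Gc$ for all values of $F$. We maintain a virtual workload, with $W_0:=\bar{\mathsf v}(0)$ and
$$W_{k+1}:=\bar{\mathsf v}(W_k+MN_{k+1})\ \text{ in a block},\qquad W_{k+1}:=\bar{\mathsf v}(W_k+K_1e)\ \text{ in a recovery}.$$
The backlog is $B_k:=q^*(W_k)+\sigma\1-Q_k$. We shall always have $B_k\in\Cc$, and $Q\ge(\sigma-\Delta)\1$ at the start of each block. At such a time, consider the polyhedron
$$\mathcal P:=\{y\in\R^m:\ y\in\Cc,\ \ B-y\in\Cc,\ \ Q+y\ge\sigma\1\},$$
which contains $B$. Hoffman's theorem \cite{Ho} states that a non--empty set $\{y:\mathbf Ay\ge\mathbf b\}$ contains a point of norm at most $H\max_i\mathbf b_i^+$, where $H$ depends only on $\mathbf A$. Hence there is $y^0\in\mathcal P$ with $|y^0|\le H\Delta$.

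Let $\Gamma:=(H+K^2+K+2)\Delta$, with $K$ as in Step 3. Move from $y^0$ towards $B$ by the distance $\Gamma\wedge|B-y^0|$. We obtain $y\in\mathcal P$ with
\begin{equation}\label{plan}
|y|\le C\Delta,\qquad|B-y|\le(|B|+H\Delta-\Gamma)^+.
\end{equation}
By Carath\'eodory's theorem, $y=\sum_jn_j\mathsf c_j$ with $0\le n_j\le C\Delta$. During the block, we keep $j$ in $\Pi_k$ until $\mathsf c_j$ has been executed $\lfloor n_j\rfloor$ times. The block stops and fails as soon as the sum of its noises $N$ exceeds $\Delta/2$ in norm. It also fails if some execution is still missing after $\ell$ steps.

We check that this is well defined. The executed part $y'$ of $y$ satisfies $y-y'\in\Cc$. During the block, the increment of $MB_k$ is $-My'$ plus an element of $\Gc$, so $B_k$ stays in $\Cc$. It does so in a recovery by the choice of $K_1$. Within a block $Q\ge(\sigma-C\Delta)\1$, so all actions are allowed if $C_1$ is large. After a successful block $|y-y'|\le C\le\Delta/2$, hence $Q\ge(\sigma-\Delta)\1$.

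For $c_1$ small, each $n_j$ is at most half the expected number of labels $j$ in $\ell$ steps. The conditional means of the noises add up to at most $C\eps\ell\le\Delta/4$. By the Azuma--Hoeffding inequality, a block fails with conditional probability at most $C\exp(-c\gamma^2\ell)$. This is at most $\eps^{10}$ for $C_2$ large.

\step3{pathwise estimates.} Put $s_k:=\zeta\cdot W_k$. Let $u_k:=s_k-s_{k-1}-\zeta\cdot MN_k\ge0$ in a block, and $u_k:=s_k-s_{k-1}\ge1$ in a recovery. By \eqref{geo} and the Lipschitz property of $q^*$, there is a constant $K\ge\mathrm{Lip}(q^*)$, independent of $c_1,C_1,C_2$, with the following two properties.
\begin{itemize}
\item Over an initial part of a block, in which $y'$ is executed and the $u_k$ add up to $u$, the pair $(B,s)$ moves to $(B',s')$ with
$$|B'-(B-y')|\le K(\Delta+u),\qquad s'\ge s+u-K\Delta.$$
\item In a recovery, $|B_k-B_{k-1}|\le Ku_k-1$.
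\end{itemize}
Let $b_i$ and $\hat s_i$ be the values of $|B|$ and $s$ at the start of cycle $i$, and let $U_i$ be the sum of the $u_k$ over that cycle. Then
\begin{equation}\label{rec}
b_{i+1}\le\max\big\{b_i-(K^2+1)\Delta,\,(K+1)\Delta\big\}+KU_i,\qquad\hat s_{i+1}\ge\hat s_i+U_i-K\Delta.
\end{equation}
If the block succeeds, this follows from \eqref{plan}. If it fails, then $b_{i+1}\le b_i+C\Delta-\sigma+KU_i$, because the recovery lasts at least $\sigma$ steps, and we take $C_1$ large.

By \eqref{rec}, $b_{i+1}-K\hat s_{i+1}\le\max\{b_i-K\hat s_i,\sigma\}$. Since $|B_0|\le Ks_0+m\sigma$, we obtain
\begin{equation}\label{inv}
|B_k|\le Ks_k+C\sigma\quad\text{for all }k.
\end{equation}

\step4{cost of the virtual workload.} Below, $C_\eps$ is a constant which may depend on $\eps$ but not on $T$. It absorbs the initial recovery. Let $\bar V(w):=\eps^{-3}V(\eps w)$. In a block, \eqref{noact} and the definition of a mechanism give
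$$\E[\bar V(W_{k+1})|\Fc_k]-\bar V(W_k)+g(W_k)\le\eta/\eps.$$
In a recovery, the left--hand side is at most $C\eps^{-2}(1+|W_k|)$. By Proposition \ref{P:V}$(ii)$ and \eqref{noact}, $\sqrt{1+V(\eps W_k)}$ moves by at most $C\eps$ in each step. So $|W_{k+j}|\le C(\eps^{-1}+|W_k|+j)$.

By Steps 1 and 2, the recovery in a cycle starting at time $k$ therefore contributes at most $C\eps^4(1+g(W_k))$ in conditional expectation. Summing over time,
\begin{equation}\label{virt}
\E[\bar V(W_T)]+(1-C\eps^4)\sum_{k<T}\E[g(W_k)]\le T(\eta/\eps+1)+C_\eps.
\end{equation}
On $\Wc$ we have $\bar V\ge c|w|^2/\eps-C_\eps$. It follows that
\begin{equation}\label{mom}
\E[s_T^2]+\eps\sum_{k<T}\E[s_k]\le CT+C_\eps.
\end{equation}

\step5{cost of the backlog.} Let $\Xi_T:=\sum_{k=1}^T(s_k+\sigma)u_k$. As $s_k-u_k+\sigma\ge0$,
$$(s_k+\sigma)u_k\le(s_k+\sigma)^2-(s_k-u_k+\sigma)^2.$$
Given $\Fc_{k-1}$, the last square has expectation at least $(s_{k-1}+\sigma)^2-C\eps(s_{k-1}+\sigma)$. By \eqref{mom} and $\eps\sigma\le1$, we get $\E[\Xi_T]\le CT+C_\eps$.

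Put $z_i:=(b_i-\sigma)^+$. By \eqref{rec}, $z_{i+1}\le(z_i-\Delta)^++KU_i$. Within cycle $i$, the sum of the $u_j$ up to time $k$ is at most $s_k-\hat s_i+K\Delta$. Together with \eqref{inv}, this gives
$$z_{i+1}^2\le z_i^2-\Delta z_i+\Delta^2+2Kz_iU_i+K^2U_i^2\le z_i^2-\Delta z_i+\Delta^2+C\sum_{k\text{ in cycle }i}(s_k+\sigma)u_k.$$
At most $T/\ell$ cycles are completed by time $T$. Summing over them,
$$\ell\sum_iz_i\le T\Delta+C\gamma^{-1}(z_0^2+\Xi_T).$$
The sum of the $|B_k|$ over the block of cycle $i$ is at most $\ell(z_i+C\sigma+KU_i)$, and $\ell\sum_iU_i\le\ell\,\Xi_T/\sigma$. By \eqref{inv} and $u_k\ge1$, the sum over all recoveries is at most $C\Xi_T$. By \eqref{inv} and \eqref{mom}, the block of the last, incomplete cycle contributes $o(T)$ in expectation. Therefore
$$\limsup_{T\to\infty}\frac1T\sum_{k<T}\E|B_k|\le C(\sigma+\gamma^{-1}).$$
Since $h\cdot Q_k\le g(W_k)+C(\sigma+|B_k|)$, the result follows from \eqref{virt}.
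\end{proof}

\section{Technical proofs for Section \ref{S5}}\label{AppC}
\begin{proof}[Proof of the lower bound in Theorem \ref{T:gen}]
Let $\rho:=\eps^{1/6}$, and let $\vp$ be given by Proposition \ref{P:id}$(i)$. Put $L_a\vp:=\frac12\mathrm{Tr}[\Sigma_aD^2\vp]-\theta_a\cdot D\vp$.

Some nominal probability charges all basic actions. Hence, among vectors $x$ indexed by the basic actions, the nominal ones span the kernel of $x\mapsto\sum_ax_a\mu_a$. By Assumption \ref{A2}$(i)$, there is then a linear map sending $\mu_a$ to $(\theta_a-\theta,\Sigma_a-I)$ for each basic $a$. This provides $y:\R^d\to\R^m$, linear in $(D\vp,D^2\vp)$, with
$$\mu_a\cdot y=L_a\vp-L\vp\quad(a\text{ basic}),\qquad|D^jy|\le C\rho^{-2-j}\quad(0\le j\le2).$$
Let $\Theta$ be the projection of $\R^m$ onto the centred ball of radius $R:=C_3\rho^{-2}$. Consider the bounded function
$$\Phi(q):=\vp(Mq)-\eps\,\Theta(q)\cdot y(Mq),$$
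and its rescaled drift $\mathcal D_a(q):=\eps^{-2}\E[\Phi(q+\eps F(a,\omega_1))-\Phi(q)]$, for $q\in\R^m_+$. There are three cases.
\begin{itemize}
\item Let $a$ be basic and $|q|\le R-1$. The workload increment has mean $O(\eps^2)$, so the increment of $y$ has mean $O(\eps^2\rho^{-4})$. Taylor's formula gives
$$\mathcal D_a=L_a\vp-\mu_a\cdot y+O\big(\eps\rho^{-4}(1+|q|)\big)=L\vp+O\big(\rho^2(1+|q|)\big).$$
\item Let $a$ be basic and $|q|>R-1$. As $\Theta$ is $1$--Lipschitz, the same expansion gives $\mathcal D_a\ge-C\rho^{-2}-C\rho^2|q|$. Thus $\mathcal D_a+h\cdot q\ge\beta$ if $C_3$ is large.
\item Let $a$ be non--basic. Then $D\vp\cdot M\mu_a\ge0$ by monotonicity, and so $\mathcal D_a\ge-C(\rho^{-2}+R\rho^{-3})\ge-C\rho^{-5}$.
\end{itemize}
Since $g(Mq)\le h\cdot q$, we have in all cases
\begin{equation}\label{last}
\mathcal D_a(q)+(1+C\rho)\,h\cdot q\ge\beta-C\rho-C\rho^{-5}\I_{\{a\text{ non--basic}\}}.
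\end{equation}
Fix a policy of finite cost, and horizons $T\to\infty$ along which $\E|Q_T|/T\to0$. For non--basic $a$ we have $\zeta\cdot M\mu_a\ge c$. Hence
$$\E[\zeta\cdot MQ_T]\ge c\sum_{k<T}\P[a_k\text{ non--basic}]-C\eps T,$$
and non--basic actions have frequency at most $C\eps$ along these horizons. We average \eqref{last} at $q=\eps Q_k$ and $a=a_k$. The drift terms telescope, and $\Phi$ is bounded. We obtain $(1+C\rho)\eps J^\eps\ge\beta-C\rho-C\eps\rho^{-5}$, which is the claim since $\eps\rho^{-5}=\rho$.
\end{proof}
\end{document}
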